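\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\p}{\mathbf p}
\newcommand{\del}{\partial}
\newcommand{\x}{\times}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{On Toric Contact Five--Manifolds and Their Stein Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lens spaces are the links of toric surface singularities. By work of Lisca and of N\'emethi and Popescu-Pampu, their minimal symplectic fillings are diffeomorphic to Milnor fibers. We prove the corresponding theorem for Stein fillings in the next dimension: every Stein filling of the link of an isolated Gorenstein toric threefold singularity is diffeomorphic to the Milnor fiber of a smoothing. The fillings are read off from the Minkowski decompositions of a lattice polygon. It follows that:
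\begin{enumerate}
\item[(a)] Each of these contact five--manifolds has finitely many Stein fillings up to diffeomorphism.
\item[(b)] For every $n\geq 1$, infinitely many of them have exactly $n$ Stein fillings up to diffeomorphism.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The link of an isolated complex singularity has a natural contact structure, and the Milnor fiber of any smoothing fills it. One would like to know whether symplectic topology produces other fillings, or whether it is as rigid as deformation theory. In dimension three this question has been answered for many links. The purpose of this paper is to answer it for an infinite class of links of dimension five.

A \emph{Stein filling} of a closed contact manifold $(Y,\xi)$ is a Stein domain $W$ whose boundary, with its field of complex tangencies, is identified with $(Y,\xi)$. It is in particular an exact symplectic filling.

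The lens space $L(p,q)$ with its standard contact structure is the link of a cyclic quotient singularity, that is, of a toric surface singularity. Extending results of Eliashberg and McDuff, Lisca classified its fillings and conjectured that they are the Milnor fibers. N\'emethi and Popescu-Pampu confirmed this.

\begin{thm}[\cite{Li1,Li2,NP}]\label{t:lisca}
Every minimal symplectic filling of the link of a toric surface singularity is diffeomorphic to the Milnor fiber of a smoothing.
\end{thm}

The proof depends on positivity of intersections of holomorphic curves in four--manifolds. In higher dimensions the basic result is due to Eliashberg, Floer and McDuff.

\begin{thm}[\cite{Mc}]\label{t:efm}
For $n\geq3$, every symplectically aspherical filling of the standard contact sphere $S^{2n-1}$ is diffeomorphic to a ball.
\end{thm}

There are similar uniqueness theorems for many subcritically fillable manifolds~\cite{BGZ}, and for the unit cotangent bundles of tori~\cite{BGM,GKZ} and of $S^3$~\cite{KO}. Other links are known to have no Stein, or no exact, fillings~\cite{PP,Zh}. Lisca's theorem is of a different kind, because the fillings it lists can be arbitrarily numerous. Theorem~\ref{t:main} below is a classification of that kind in dimension five.

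Our method is to attach a plane curve to an unknown filling, by counting holomorphic disks bounded by a Lagrangian torus. Quantum cohomology bounds the genus of this curve from above, and the deformation theory of plane curves bounds it from below. The two bounds meet, and this forces a Minkowski decomposition. For the Milnor fibers themselves, the relation between disk counts and Minkowski decompositions is due to Lau~\cite{La}. The relation between disk counts and the spectrum of quantum cohomology goes back to Auroux, Kontsevich and Seidel~\cite{Au}, and we use it in the form given by Biran and Cornea~\cite{BC1,BC2}.

\section{Stein fillings of $(Y_P,\xi_P)$}\label{s:results}

Throughout, $P\subset\R^2$ is a convex lattice polygon with vertices $v_1,\dots,v_N$ in counterclockwise order, whose edge vectors $e_i=v_{i+1}-v_i$ are primitive. Let $X_P$ be the affine toric threefold defined by the cone $\sigma$ over $P\x\{1\}$. Every isolated Gorenstein toric threefold singularity has this form. Let $(Y_P,\xi_P)$ be the link of $X_P$. Its fundamental group is the finite cyclic group $\Z^2/\langle e_1,\dots,e_N\rangle$, and $b_2(Y_P)=N-3$~\cite{Le}.

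\begin{defi}
Let $\bZ_P$ be the set of partitions of $\{e_1,\dots,e_N\}$ into pairs $\{e,-e\}$ and triples $\{e,e',e''\}$ with $e+e'+e''=0$ and $\det(e,e')=\pm1$.
\end{defi}

An element $\p\in\bZ_P$ with $k+1$ parts is the same thing as a Minkowski decomposition $P=P_0+\dots+P_k$ into primitive segments and unimodular triangles. Altmann~\cite{Al} showed that these decompositions index the smoothing components of the versal deformation of $X_P$, and described the smoothings as follows. Let $\epsilon_0,\dots,\epsilon_k$ be the standard basis of $\Z^{k+1}$, and let $\mathcal X$ be the toric variety of the cone spanned by the sets $P_i\x\{\epsilon_i\}$. The last $k+1$ coordinates give monomial functions $z_0,\dots,z_k$ on $\mathcal X$. The map
\begin{equation}\label{e:altmann}
(z_1-z_0,\dots,z_k-z_0)\colon\mathcal X\to\C^k
\end{equation}
is flat, its central fiber is $X_P$, and its general fiber is smooth. We denote the Milnor fiber of this smoothing by $W_P(\p)$.

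\begin{thm}\label{t:main}
\begin{enumerate}
\item[(a)] If $\p\in\bZ_P$ has $k+1$ parts, then $W_P(\p)$ is a Stein filling of $(Y_P,\xi_P)$ with $b_2=N-3-k$ and $b_3=k$. If $Y_P$ is simply connected, then $W_P(\p)$ is diffeomorphic to the boundary connected sum
\begin{equation}\label{e:model}
\natural^{\,N-3-k}(S^2\x D^4)\ \natural\ \natural^{\,k}(S^3\x D^3).
\end{equation}
\item[(b)] Every Stein filling of $(Y_P,\xi_P)$ is diffeomorphic to $W_P(\p)$ for some $\p\in\bZ_P$.
\end{enumerate}
\end{thm}

If $Y_P$ is not simply connected then no triple can occur, so $\bZ_P$ has at most one element. Hence, in all cases, \emph{the diffeomorphism types of Stein fillings of $(Y_P,\xi_P)$ correspond bijectively to the numbers of parts of the partitions in $\bZ_P$}. In particular there are finitely many.

The theorem classifies Stein fillings up to diffeomorphism. We make no claim about their symplectic deformation types, about arbitrary exact fillings, or about non--Gorenstein singularities.

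\section{Examples}\label{s:examples}

\noindent\textbf{First Example.} If $P$ is a unimodular triangle, then $Y_P=S^5$ and we recover Theorem~\ref{t:efm} for Stein fillings of $S^5$. If $P$ is the unit square, then $Y_P$ is the unit cotangent bundle of $S^3$, and the only Stein filling is $S^3\x D^3$, in agreement with~\cite{KO}.

\medskip
\noindent\textbf{Second Example.} Let $H$ be the hexagon with edges $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$. Then $X_H$ is the cone over the del Pezzo surface of degree six. The edges can be split into two triples or into three pairs. So there are exactly two Stein fillings, with $(b_2,b_3)=(2,1)$ and $(1,2)$.

\medskip
\noindent\textbf{Third Example.} Choose $j\geq1$ images of $H$ under $SL_2(\Z)$ with no edge direction in common, and let $P$ be their Minkowski sum. It has $6j$ edges, so an element of $\bZ_P$ has between $2j$ and $3j$ parts. Splitting each hexagon in either way realizes all these values. Thus $(Y_P,\xi_P)$ has exactly $j+1$ Stein fillings.

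Now start from this polygon, or from the unit square, and repeatedly add a pair of primitive edges $\pm e$ more than twice as long as all the previous ones. By the triangle inequality the new edges lie in no triple, so the number of fillings does not change, while $b_2(Y_P)$ grows. This shows that \emph{for every $n\geq1$ there are infinitely many links $(Y_P,\xi_P)$ with exactly $n$ Stein fillings up to diffeomorphism}.

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

Let $L$ be a free orbit of the compact torus in a smooth toric variety $U$. Intersection with the toric divisors identifies $H_2(U,L)$ with the free abelian group on the rays of the fan. Each basis element has Maslov index $2$, and its boundary is the primitive generator of the ray. For $Y=Y_P\simeq X_P\setminus\{0\}$ we get $H_2(Y,L)=\Z^N$, with a basis $\beta_1,\dots,\beta_N$ such that $\del\beta_i=(v_i,1)$. The map $H_2(L)\to H_2(Y)$ factors through $\bigwedge^2H_1(Y)=0$, so $H_2(Y)=\ker\del$. For a set $I$ of edges with sum zero, put
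\[
\tau_I=\sum_{e_i\in I}(\beta_{i+1}-\beta_i)\in H_2(Y).
\]
If $I$ runs over the parts of a partition into such sets, the only relation among the $\tau_I$ is that their sum vanishes, and the quotient of $\Z^N$ by their span is free.

Let $W$ be a Stein filling of $Y$. It has handles of index at most three. Therefore $(W,Y)$ is $2$--connected, $H_3(W)$ is free, and $H_i(W)=0$ for $i\geq4$. Also $c_1(W)=0$, because $H^2(W)$ injects into $H^2(Y)$. Put
\[
K=\ker\bigl(H_2(Y)\to H_2(W)\bigr),\qquad k=\operatorname{rk}K .
\]
Then $H_2(W)=H_2(Y)/K$, and by duality $H_3(Y)\to H_3(W)$ has rank $k$. The symplectic content of Theorem~\ref{t:main} is the following statement.

\begin{thm}\label{t:homology}
There is a partition $\p\in\bZ_P$, with $k+1$ parts, such that $K$ is spanned by the classes $\tau_I$, $I\in\p$. Moreover, $b_3(W)=k$.
\end{thm}

We first deduce Theorem~\ref{t:main} from it.

\begin{lem}\label{l:model}
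If $Y$ is simply connected, then $W$ is diffeomorphic to~\eqref{e:model}.
\end{lem}

\begin{proof}
$W$ is simply connected with free homology, so it is homotopy equivalent to a wedge of $N-3-k$ two--spheres and $k$ three--spheres. Its intersection form vanishes, since $H_3(Y;\Q)\to H_3(W;\Q)$ is onto. By the Whitney trick the spheres can be embedded disjointly. Their normal bundles are trivial, because $w_2(W)=0$ and $\pi_2(SO(3))=0$. Joining their neighborhoods gives an embedding of~\eqref{e:model} in $W$ which is a homotopy equivalence. The complement is a simply connected six--dimensional $h$--cobordism, hence a product.
\end{proof}

\noindent\textbf{Part (a).} A Milnor fiber is a Stein filling of the link. Suppose that $\p$ has $k+1$ parts, so that it has $N-2-2k$ triples. The two--torus corresponding to $\Z^2\x0$ acts on $W_P(\p)$. At a point of a general fiber of~\eqref{e:altmann} at most one $z_i$ vanishes, so the point lies in the orbit of the cone over a (possibly empty) face of one $P_i$. It is fixed exactly when this face is a triangle. The orbit of a triangle $P_i$ has coordinates $z_j$, $j\neq i$, and meets $W_P(\p)$ once. Hence $\chi(W_P(\p))=N-2-2k$. On the other hand, Theorem~\ref{t:homology} gives $\chi(W)=N-2-2\operatorname{rk}K$ for every Stein filling. So $\operatorname{rk}K=k$ for $W_P(\p)$, and (a) follows from Theorem~\ref{t:homology} and Lemma~\ref{l:model}.

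\medskip
\noindent\textbf{Part (b).} Let $\p$ be given by Theorem~\ref{t:homology}, and put $W_0=W_P(\p)$. If $Y$ is simply connected, then $W$ and $W_0$ are both diffeomorphic to~\eqref{e:model}.

Otherwise $\bZ_P=\{\p\}$, so $W$ and $W_0$ have the same $K$. The universal cover $\wt Y$ is the link defined by $P$ in the lattice spanned by its edges. The deck group lies in the torus and therefore acts trivially on $H_*(\wt Y)$. Lemma~\ref{l:model} applies to $\wt W$ and $\wt W_0$, so $H_*(\wt Y)$ surjects onto the homology of each. The two surjections have the same kernel. Indeed, in degree two it is the saturated subgroup determined by $K\otimes\Q$, and in degree three it is the annihilator of this subgroup.

Let $Z$ be a three--dimensional spine of $W_0$. The only obstruction to deforming $Z$ into $Y$ lies in $H^3(Z;\pi_3(W_0,Y))$, and the coefficients form a subgroup of $H_2(\wt Y)$. This cohomology group is torsion free because $H_2(Z)$ is free. By transfer it injects into the corresponding group for $\wt Z$, where the obstruction vanishes by Lemma~\ref{l:model}. We obtain a map $Z\to Y$. By the previous paragraph, its composition with $Y\subset W$ is also a homotopy equivalence.

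By Wall's embedding theorem~\cite{Wa}, the $1$--connected map $Z\to Y\x[0,1]$ is homotopic to a simple homotopy equivalence onto a codimension zero submanifold $U$ with $\pi_1(\del U)\cong\pi_1(U)$. Placing $U$ in the collars, we write each of $W$ and $W_0$ as the union of $U$ and an $h$--cobordism from $\del U$ to $Y$. For a nontrivial character $\zeta$ of $\pi_1(Y)$, both ends are $\zeta$--acyclic. Since they have odd dimension, their Reidemeister torsions and the Whitehead torsion $\tau$ of either cobordism satisfy $|\Delta_\zeta(Y)|=|\Delta_\zeta(\del U)|\,|\zeta(\tau)|^2$. The numbers $|\zeta(\tau)|$ determine an element $\tau$ of the Whitehead group of a finite cyclic group, and $\tau$ determines the $h$--cobordism relative to $\del U$~\cite{Mi}. Thus $W$ is diffeomorphic to $W_0$.

\medskip
It remains to prove Theorem~\ref{t:homology}. The argument has six steps.

\subsection*{Step 1. Disks and quantum cohomology}
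Given an algebraically closed field $\Bbbk\supset\C$, let $\La$ be the Novikov field of series $\sum c_iT^{a_i}$ with $c_i\in\Bbbk$, $a_i\in\R$ and $a_i\to+\infty$. It is algebraically closed. Let $\La_0$ be its valuation ring.

Let $L$ be a Lagrangian torus, with an orientation and a spin structure, in a symplectic six--manifold $(M,\omega)$. Suppose that a compatible almost complex structure $J$ has the following properties.
\begin{enumerate}
\item[(i)] Outside a compact set there is a plurisubharmonic exhausting function, and the nonconstant $J$--spheres there are regular with $c_1>0$.
\item[(ii)] Nonconstant $J$--disks with boundary on $L$ have Maslov index at least $2$.
\item[(iii)] Nonconstant $J$--spheres have $c_1\geq0$, and $c_1>0$ if they meet $L$.
\end{enumerate}
Fix an area bound $A$. By Gromov compactness, (ii) and (iii) persist for curves of area less than $A$ after a small, compactly supported, generic perturbation of $J$. After this perturbation there are finitely many simple spheres with $c_1=0$ and area less than $A$. Meeting one of them is a condition of codimension two on a disk. So for a class $\beta$ of Maslov index $2$ with $\omega(\beta)<A$, there is a well defined signed number $n_\beta$ of disks in class $\beta$ whose boundary passes through a generic point of $L$. It is independent of $A$, and it is invariant under deformations of $(\omega,L,J)$ which preserve (i)--(iii). We put $n_\beta=0$ for all other classes.

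Let $\rho\colon H_2(M,L)\to\La_0^\x$ be a homomorphism, and write $z^\beta=\rho(\beta)T^{\omega(\beta)}$. Let $QH(M)$ be $H^*(M;\La)$ with the quantum product in which spheres are given these weights. For $a\in H^2(M,L)$ put $\hat a=\sum_\beta a(\beta)n_\beta z^\beta\in\La$.

\begin{prop}\label{p:floer}
Suppose that $\sum_\beta n_\beta z^\beta\,\del\beta=0$ in $H_1(L;\La)$. If the images of $a_1,\dots,a_r\in H^2(M,L)$ satisfy a polynomial relation in $QH(M)$, then $\hat a_1,\dots,\hat a_r$ satisfy the same relation.
\end{prop}

\begin{proof}
For monotone $L$, Biran and Cornea~\cite{BC1} construct the pearl complex of $L$, a unital product on it, and an action of $QH(M)$ on its homology. Orientations and the coefficients $\rho$ are treated in~\cite{BC2}. Under (i)--(iii) these constructions can be carried out over $\La_0/(T^A)$, for every $A$. They involve moduli spaces of dimension at most one, and monotonicity is used for three purposes.

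First, it bounds areas. We have imposed an area bound, and (i) keeps the curves in a compact set. Second, it ensures that a disk bubble, or the reduction of non--simple disks to simple ones, removes Maslov index at least $2$. This is (ii). Third, it excludes sphere bubbles. Those with $c_1>0$ are excluded by the same index count. Those with $c_1=0$ are excluded as in the construction of the quantum product on a semipositive manifold~\cite[Chapters 6, 11]{MS}, where $J$ is allowed to depend slightly on the domain on the component carrying the interior marked points. Namely, removing such bubbles leaves a configuration which meets one of finitely many spheres, and this lowers the dimension by two. If a bubble carries an interior marked point, the constraint there has codimension at most two, since otherwise it misses these spheres. It is replaced by the condition that the marked point lie on one of the spheres, which has codimension four.

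Now use a perfect Morse function on $L$. The differential of a generator of degree one counts disks of Maslov index $2$, and it vanishes by hypothesis. Products of these generators span the complex, so the whole differential vanishes by the Leibniz rule. Hence the unit $1_L$ generates a free submodule of the homology. A class $a\in H^2(M,L)$ restricts to zero on $L$, so only disks of Maslov index $2$ contribute to $a\cdot1_L$, and $a\cdot1_L=\hat a\,1_L$. After scaling the relation so that its coefficients lie in $\La_0$, we find that it holds for the $\hat a_i$ modulo $T^A$. Finally, let $A\to\infty$.
\end{proof}

\subsection*{Step 2. Enlarging the filling}
Let $g_P$ be the number of interior lattice points of $P$. Choose a square $Q=[-n,n]^2$ containing $P$ in its interior, with $8n\geq g_P+N$, and define $g_Q$ in the same way. Let $V$ be the set of lattice points of $Q$ which are not interior to $P$. It has $d=g_Q+8n-g_P$ elements.

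Take a strictly convex function which vanishes at the vertices of $P$ and is positive at the other points of $V$, and let $\lambda_v$, $v\in V$, be its values. Perturb the positive values so that they are linearly independent over $\Q$. The lower convex hull of the points $(v,\lambda_v)$ then defines a subdivision of $Q$ with vertex set $V$, whose two--cells are $P$ and unimodular triangles.

For large $R$, let $\Delta_R\subset\R^2\x\R$ be the polyhedron of points $(m,h)$ with
\[
\langle m,v\rangle+h+\lambda_v\geq0\quad(v\in V),\qquad |m_1|,|m_2|\leq R .
\]
It is the moment image of a toric K\"ahler variety $M_0$~\cite{BGL}. The rays of the fan are $(v,1)$ for $v\in V$, and $(1,0,0)$, $(0,1,0)$, $(-1,0,0)$, $(0,-1,0)$. Call the corresponding divisors $D_v$ and $E_1,\dots,E_4$, and the corresponding relative classes $\beta_v$ and $\gamma_1,\dots,\gamma_4$. Thus $\beta_i=\beta_{v_i}$. If $L$ is the torus over $(m,h)$, the areas of these classes are
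\begin{equation}\label{e:areas}
\langle m,v\rangle+h+\lambda_v\qquad\text{and}\qquad R+m_1,\ R+m_2,\ R-m_1,\ R-m_2 .
\end{equation}
A maximal cone is either the cone over a cell, or is spanned by a unit segment of $\del Q$ and its outer normal, or by a corner of $Q$ and its two outer normals. So all the maximal cones except $\sigma$ are smooth. The character $(0,0,1)$ is a proper holomorphic function $w\colon M_0\to\C$ with divisor $\sum D_v$, and its fibers $S_c$ for $c\neq0$ are copies of $\CP^1\x\CP^1$. Moving the facet of $E_j$ outwards does not change the fan, so $E_j$ has nonnegative degree on every compact curve.

Near the origin, $\Delta_R$ coincides with the dual cone of $\sigma$. A punctured neighborhood of the corresponding point of $M_0$ is therefore symplectomorphic to the negative end of the symplectization of $Y$~\cite{KL}. Replace a small neighborhood of this point by a rescaled copy of $W$, and call the resulting symplectic manifold $M$.

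\begin{lem}\label{l:betti}
$H_2(M,L)=\Gamma\oplus\Z^4$, where $\Gamma=\Z^V/K$. Moreover $b_1(M)=b_5(M)=0$, the even Betti numbers of $M$ add up to $2(d-k+1)$, and $k\leq b_3(W)\leq k+b_3(M)$.
\end{lem}

\begin{proof}
The pair $(M,M\setminus W)$ has the homology of $(W,Y)$. The sequence of the triple $(M,M\setminus W,L)$ gives the first statement. The sequence of $(M,L)$ then gives $b_1=0$ and $b_2=d-k+1$.

The space $M/W\simeq M_0$ retracts onto $\bigcup D_v$. Hence $b_5=b_6=0$, and there is an exact sequence
\[
0\to H_4(M;\Q)\to\Q^V\to H_3(W;\Q)\to H_3(M;\Q).
\]
The middle map sends $D_v$ to $D_v\cap Y$. These cycles span $H_3(Y;\Q)$, so the map has rank $k$. Thus $b_4=d-k$, and the bounds on $b_3(W)$ follow.
\end{proof}

\subsection*{Step 3. Counting disks}
Let $L$ lie over an interior point of $\Delta_R$, and let $r$ be the value of $|w|$ on $L$. Take the neighborhood replaced by $W$ to lie inside $\{|w|<r/2\}$, and let $J$ be the toric complex structure outside $W$. Write $\deg\beta$ for the winding number of $w$ along $\del\beta$. Checking on generators, we see that $\beta$ has Maslov index
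\[
2\Bigl(\deg\beta+\sum_j\beta\cdot E_j\Bigr),
\]
and that $\deg\beta=\beta\cdot S_c$ for $r/2<|c|<r$.

We verify (i)--(iii). A $J$--sphere has nonnegative intersection with every $E_j$, so it has $c_1\geq0$. Its intersection number with $S_c$ is zero. So if it meets $\{|w|>r/2\}$ it lies in a fiber, where it is regular and has $c_1\geq2$. This gives (iii), and also (i), using the function $|w|^2$. For a $J$--disk, $\deg\beta$ and the $\beta\cdot E_j$ are nonnegative. If $\deg\beta=0$, the disk misses $\{r/2<|w|<r\}$, so it lies in a fiber by the maximum principle. If it also misses the $E_j$, it is constant. This gives (ii).

The admissible choices of $R$, $L$, $J$ and the size of $W$ form a connected family. Hence the numbers $n_\beta$ do not depend on them. For $\beta\in\Gamma$ of degree one write $\del\beta=(v(\beta),1)$. Let $\lambda\colon\Gamma\to\R$ be the homomorphism sending $\beta_v$ to $\lambda_v$.

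\begin{lem}\label{l:disks}
\begin{enumerate}
\item[(a)] $n_{\gamma_j}=\pm1$. Every other class $\beta$ with $n_\beta\neq0$ lies in $\Gamma$ and has degree one.
\item[(b)] For such a class $\beta$, we have $v(\beta)\in Q$, and $(v(\beta),\lambda(\beta))$ lies on or above the lower convex hull of the points $(v,\lambda_v)$.
\item[(c)] For $v\in V$ we have $n_{\beta_v}=\pm1$, and every other such class with $v(\beta)=v$ has $\lambda(\beta)>\lambda_v$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A class with $n_\beta\neq0$ contains a stable $J$--disk. So one of the numbers $\deg\beta$, $\beta\cdot E_j$ is $1$ and the others vanish. If $\deg\beta=0$, the disk lies in a fiber $\CP^1\x\CP^1$. It is then one of the four standard disks there, which are regular~\cite{CO}.

(b) The area $\langle m,v(\beta)\rangle+h+\lambda(\beta)$ is positive on the interior of $\Delta_R$ for all large $R$. The claim follows by convex duality.

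(c) Fix a point in the relative interior of the facet of $D_v$, and let $L$ approach the orbit over it. By the monotonicity lemma, there is a fixed $\hbar>0$ such that disks of area less than $\hbar$ stay in a small neighborhood of this orbit, inside the chart $\C\x(\C^*)^2$. In that chart there is exactly one disk of Maslov index $2$ through each point of $L$. It is regular and has class $\beta_v$. A class with $v(\beta)=v$ and $\lambda(\beta)\leq\lambda_v$ has area at most $\omega(\beta_v)$, which is eventually less than $\hbar$.
\end{proof}

\subsection*{Step 4. Two plane curves}
Write $\Gamma=\Gamma_0\oplus\Gamma_1$ with $\Gamma_0$ free and $\Gamma_1$ finite, and fix any character $\theta\colon\Gamma_1\to\C^*$. Let $\Bbbk'$ be an algebraic closure of the fraction field of $\C[\Gamma_0]$. Let $\Bbbk$ be an algebraic closure of $\Bbbk'(q_1,\dots,q_4)$, and let $\La'\subset\La$ be the two Novikov fields. The variables $q_j$ are algebraically independent over $\La'$. Define $\psi\colon H_2(M,L)\to\Bbbk^*$ to be tautological on $\Gamma_0$ and equal to $\theta$ on $\Gamma_1$, with $\psi(\gamma_j)=n_{\gamma_j}q_j$. Writing $\mathbf x^v$ for monomials in $x,y$, put
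\[
F=\sum_{\beta\in\Gamma}n_\beta\,\psi(\beta)\,T^{\lambda(\beta)}\,\mathbf x^{v(\beta)},\qquad
G=q_1x+q_2y+\frac{q_3}x+\frac{q_4}y .
\]
By Lemma~\ref{l:disks} and Gromov compactness, $F$ is a Laurent polynomial over $\La'_0$. Its Newton polygon is $Q$, and the valuations of its coefficients induce the subdivision of Step~2.

Let $f$ be the reduction of $F$ to $\Bbbk'$. Its Newton polygon is $P$, and its coefficient at $v_i$ is $c_i=n_{\beta_i}\psi(\beta_i)$. Since the positive $\lambda_v$ are independent over $\Q$, the classes contributing to $f$ are those in the subgroup $\Z^N/K$ of $\Gamma$.

The edges of $P$ are primitive. So $f$ has no repeated factor, and in the toric surface of $P$ the curve $f=0$ meets each boundary divisor once, transversely. Let $f$ have $l+1$ irreducible factors, and let $g(f)$ be the sum of their geometric genera. Write $\delta$ for the sum of the delta invariants of the singular points of a curve in the torus. The curve $f=0$ has arithmetic genus $g_P$, so
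\begin{equation}\label{e:deltaf}
\delta(f)=g_P+l-g(f)<8n .
\end{equation}

\begin{lem}\label{l:curve}
$F$ is irreducible. The closure of $\{F=0\}$ in $\mathbb P^1\x\mathbb P^1$ meets the toric boundary transversely at $8n$ smooth points. Moreover, $\delta(F)\leq\delta(f)$.
\end{lem}

\begin{proof}
The tropical curve of $F$ is dual to the subdivision. All its edges have weight one, and all its vertices other than the one dual to $P$ are trivalent. In a factorization of $F$, each edge belongs to exactly one factor. By balancing, the three edges at a trivalent vertex belong to the same factor. The tropical curve remains connected when the vertex dual to $P$ is removed, so all edges belong to one factor, and the other factor is a monomial.

Along each side of $Q$ the values $\lambda_v$ are strictly convex. So the roots of the corresponding polynomial have distinct valuations and are simple. This proves the second statement.

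The initial forms of $F$ along edges and triangles define smooth curves in the torus. Hence the singular points of $F$ have coordinates of valuation zero, and they reduce to singular points of $f$ in the torus. In a family of reduced complex plane curves, the delta invariant of a point is at least the sum of those of the points which converge to it~\cite[Section II.2.6]{GLS}. This is a statement about the Zariski closure of a constructible set of curves with marked points, defined over $\C$. It therefore also holds for the specialization $\La'_0\to\Bbbk'$.
\end{proof}

\subsection*{Step 5. The genus of $F$}
Let $C$ be the normalization of the closure of $\{F=0\}$. Its genus is $g=g_Q-\delta(F)$. Let $D\subset C$ consist of the $8n$ points at infinity. Let $B$ be the divisor of common zeros of $dx$ and $dy$ on $C\setminus D$, and put $\kappa=\deg B$. A branch of multiplicity $\mu$ contributes $\mu-1$ to $\kappa$, so $\kappa\leq\delta(F)<8n$.

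\begin{prop}\label{p:genus}
$\delta(F)=g_P+k$ and $b_3(W)=k$.
\end{prop}

\begin{proof}
\emph{The lower bound.} This is a form of the classical estimate for families of plane curves (compare~\cite{DH}). Each $a\in\operatorname{Hom}(\Gamma,\C)$ defines a derivation $\del_a$ of $\Bbbk'$ with $\del_a\psi(\beta)=a(\beta)\psi(\beta)$. Let it act coefficientwise on $\La'$, and on polynomials and power series over $\La'$.

The polynomials $\del_aF$ span a space of dimension $d-k$ over $\La'$. Indeed, a relation among them gives a homomorphism $a\colon\Gamma\to\La'_0$, with nonzero reduction, such that $\sum a(\beta)n_\beta\psi(\beta)T^{\lambda(\beta)}\mathbf x^{v(\beta)}=0$. By Lemma~\ref{l:disks}(c), every $a(\beta_v)$ then has positive valuation. This is impossible, since the $\beta_v$ generate $\Gamma$.

Each $\del_aF$ is supported in $Q$. So the form
\[
\eta_a=\frac{\del_aF}{xy\,F_y}\,dx
\]
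on $C$ has at most simple poles along $D$. By irreducibility, the only polynomials supported in $Q$ which vanish on $C$ are the scalar multiples of $F$. Hence the $\eta_a$ span a space of dimension at least $d-k-1$.

Let $(x(t),y(t))$ be a local parametrization at a point of $C\setminus D$. Applying $\del_a$ and $d$ to $F(x(t),y(t))=0$ gives
\[
xy\,\eta_a=(\del_ax)\,dy-(\del_ay)\,dx .
\]
Thus $\eta_a$ is regular on $C\setminus D$ and vanishes along $B$. Since $\deg(D-B)>0$, Riemann--Roch yields
\begin{equation}\label{e:lower}
d-k\leq g+8n-\kappa .
\end{equation}

\emph{The upper bound.} The form $dG|_C$ is the generic member of a linear system of degree $2g-2+16n$, defined over $\La'$, with base divisor $B$. By Bertini's theorem it has $2g-2+16n-\kappa$ further zeros. They are distinct, and none is defined over $\La'$, so they are smooth points of $\{F=0\}$. The differential of $G$ on the torus does not vanish at them, because the coordinates of its zeros are algebraically independent over $\La'$. So at each of these points $(x,y)$ there is a $u\in\La^*$ such that $(x,y,u)$ is a critical point of
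\[
uF(x,y)+T^RG(x,y).
\]
The coordinates $x,y$ and the number $T^{-R}u$ do not depend on $R$. Fix $R$ so large that the valuations $(m,h)$ of all these critical points lie in the interior of $\Delta_R$.

Form $QH(M)$ with the weights $\psi(\beta)T^{\omega(\beta)}$. Let $\mathcal A$ be the subalgebra generated by $E_1/\psi(\gamma_1)T^R$ and $E_2/\psi(\gamma_2)T^R$. Using these generators, multiplied by the signs $n_{\gamma_1}$ and $n_{\gamma_2}$, regard $\operatorname{Spec}\mathcal A$ as a finite subset of $\La^2$. Given a critical point, let $L$ be the torus over its valuation. The triple $(T^{-m_1}x,T^{-m_2}y,T^{-h}u)$ is a character of $H_1(L)$ with values in $\La_0^\x$. Let $\rho$ be its product with $\psi$. By~\eqref{e:areas} the hypothesis of Proposition~\ref{p:floer} holds, and $\hat E_1=q_1T^Rx$, $\hat E_2=q_2T^Ry$. Hence $(x,y)\in\operatorname{Spec}\mathcal A$.

There are four more points. A sphere which meets a distant fiber $S_c$ lies in it, so restriction $QH(M)\to QH(S_c)$ is a ring homomorphism. The quantum ring of $\CP^1\x\CP^1$ gives four points of $\operatorname{Spec}\mathcal A$, with
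\begin{equation}\label{e:four}
x^2=\pm q_3/q_1,\qquad y^2=\pm q_4/q_2
\end{equation}
for a fixed choice of signs. They do not lie on $\{F=0\}$. By Lemma~\ref{l:betti},
\begin{equation}\label{e:upper}
(2g-2+16n-\kappa)+4\leq\dim\mathcal A\leq2(d-k+1).
\end{equation}

\emph{Comparison.} By~\eqref{e:lower}, the right--hand side of~\eqref{e:upper} is at most $2g+16n+2-2\kappa$. Hence $\kappa=0$, and all our inequalities are equalities. So $g=d-k-8n=g_Q-g_P-k$, which is the first assertion. Moreover, the points we have found are all the points of $\operatorname{Spec}\mathcal A$.

The odd cohomology of $M$ is $H^3(M;\La)$, so this space is an $\mathcal A$--module. For degree reasons, multiplication by $E_1$ on it counts spheres with $c_1=1$. By the divisor axiom their intersection number with $E_1$ is nonzero. Their intersection numbers with the $E_j$ are nonnegative and add up to $c_1$, so they are $1,0,0,0$. Thus $E_1$ acts as $q_1$ times a matrix over $\La'$, and likewise $E_2$ acts as $q_2$ times such a matrix. If $H^3(M;\La)\neq0$, a common eigenvector would give a point of $\operatorname{Spec}\mathcal A$ defined over $\La'$. We have seen that there is no such point. So $b_3(M)=0$, and $b_3(W)=k$ by Lemma~\ref{l:betti}.
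\end{proof}

\subsection*{Step 6. The factors of $f$}
Lemma~\ref{l:curve}, Proposition~\ref{p:genus} and~\eqref{e:deltaf} give
\begin{equation}\label{e:factors}
l\geq k+g(f).
\end{equation}
Each edge of $P$ is an edge of the Newton polygon of exactly one factor of $f$, where a segment is regarded as having two opposite edges. This defines a partition $\p$ of the edges into $l+1$ sets $I$ with sum zero. Let $f_I$ be the factor corresponding to $I$, and $P_I$ its Newton polygon.

The coefficients of $f_I$ at the two ends of an edge $e_i\in I$ have ratio $s_i=c_{i+1}/c_i$. Going around $P_I$ we obtain
\begin{equation}\label{e:product}
\prod_{e_i\in I}s_i=1,\qquad\text{that is,}\qquad
\psi(\tau_I)=\prod_{e_i\in I}n_{\beta_i}n_{\beta_{i+1}}=\pm1 .
\end{equation}
So $\tau_I$ is a torsion element of $\Gamma$, and $l\leq k$. By~\eqref{e:factors}, $l=k$ and every $f_I$ defines a rational curve.

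The $\tau_I$ now span $K\otimes\Q$. This determines $\p$, which is therefore independent of the character $\theta$. By~\eqref{e:product}, $\theta(\tau_I)$ takes the same value for all $\theta$, so $\tau_I=0$ in $\Gamma$. The span of the $\tau_I$ is saturated in $\Z^N$, so it equals $K$. In particular, $\Gamma$ is free.

It remains to show that $\p\in\bZ_P$. The character group of $\Z^N/K$ is the torus
\begin{equation}\label{e:torus}
\C^*\x\prod_{I\in\p}\Bigl\{(s_i)_{e_i\in I}\ \Big|\ \prod s_i=1\Bigr\},
\end{equation}
with $c_1$ as first coordinate. The polynomial $f/c_1$ is defined over the field $\Bbbk_0=\C(s_1,\dots,s_N)$. So is each $f_I$, up to a scalar, because distinct factors have distinct Newton polygons.

\begin{lem}\label{l:empty}
If $I$ has at least three edges, then $P_I$ is a unimodular triangle or a unimodular parallelogram.
\end{lem}

\begin{proof}
Renumber the edges of $I$ as $e_1,\dots,e_r$ in cyclic order. The normalization of $f_I=0$ is a curve of genus zero with $r$ points $t_1,\dots,t_r$ at infinity, all defined over $\Bbbk_0$. Choose a coordinate $t$ with $t_1=0$, $t_2=1$ and $t_r=\infty$. On this curve
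\[
\mathbf x^v=c(v)\prod_{j<r}(t-t_j)^{\det(e_j,v)}
\]
for a homomorphism $c\colon\Z^2\to\Bbbk_0^*$, and $\mathbf x^{e_i}$ takes the value $-1/s_i$ at $t_i$.

Thus the field generated over $\C$ by the $r-1$ elements $c(1,0)$, $c(0,1)$, $t_3,\dots,t_{r-1}$ contains $\C(s_1,\dots,s_{r-1})$. The latter field has transcendence degree $r-1$, and by~\eqref{e:torus} it is algebraically closed in $\Bbbk_0$. So these $r-1$ elements are algebraically independent, and the two fields coincide.

Order the Laurent monomials in these elements, compatibly with multiplication, so that $1<t_3<\dots<t_{r-1}$. Put
\[
c'(v)=c(v)\prod_{3\leq j<r}t_j^{\det(e_j,v)},\qquad d_i=\det(e_1+\dots+e_{i-1},e_i).
\]
The leading monomials of $1/s_1$ and $1/s_2$ are $c'(e_1)$ and $c'(e_2)$. For $3\leq i<r$, the leading monomial of $1/s_i$ is
\[
c'(e_i)\,t_i^{d_i}\prod_{3\leq j<i}t_j^{-\det(e_j,e_i)} .
\]
The numbers $d_2,\dots,d_{r-1}$ are positive, being twice the areas of the triangles which subdivide $P_I$ from one vertex. So our $r-1$ leading monomials are independent and generate a subgroup of index $d_2\cdots d_{r-1}$. (This is Mikhalkin's tropical multiplicity~\cite{Mk}.) The leading monomial of any nonzero element of $\C(s_1,\dots,s_{r-1})$ lies in this subgroup. Hence every $d_i$ equals $1$.

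By Pick's formula, $P_I$ contains no lattice points other than its vertices. No two vertices are then congruent modulo $2$, so $r\leq4$. A lattice quadrilateral with this property is a unimodular parallelogram.
\end{proof}

\begin{lem}\label{l:square}
No $P_I$ is a parallelogram.
\end{lem}

\begin{proof}
Let $\widehat W$ be the symplectic completion of $W$, and let $L\subset\widehat W$ be the torus over $(0,h)$ in its conical end. Then $H_2(\widehat W,L)=\Z^N/K$, and every $\beta_i$ has area $h$. So $L$ is monotone, and (i)--(iii) hold. Take $h$ small and $W$ smaller still. By the monotonicity lemma, disks of area $h$ stay in the part which $\widehat W$ and $M$ have in common. So the disk counts of $L\subset\widehat W$ are the numbers $n_\beta$ which appear in $f$.

Regard the coefficients of $f$ as regular functions on the torus~\eqref{e:torus}. By Lemma~\ref{l:empty}, the coefficients of each factor, suitably normalized, are monomials in its own variables $s_i$. The factorization of $f$ therefore holds at every point of this torus.

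Suppose that $P_I$ is a parallelogram. After a monomial change of $x$ and $y$, we have $f_I=1+b_1x+b_2y+b_3xy$, where $b_1,b_2,b_3$ are coordinates on the corresponding factor of~\eqref{e:torus}. Set $b_1=b_2=b_3=1$. Choose the remaining coordinates so that the other factors of $f$ do not vanish at $(x,y)=(-1,-1)$. At this point $f=f_x=f_y=0$, while $\del f/\del b_3\neq0$.

Let $\rho$ be the product of the chosen character of $\Z^N/K$ with the character $(-1,-1,1)$ of $H_1(L)$. It satisfies the hypothesis of Proposition~\ref{p:floer}. The class $a\in H^2(\widehat W,L)$ corresponding to $b_3\,\del/\del b_3$ has $\hat a\neq0$. But $\widehat W$ is exact, so its quantum product is the cup product, and $a^2\in H^4(W)=0$. This contradicts Proposition~\ref{p:floer}.
\end{proof}

By Lemmas~\ref{l:empty} and~\ref{l:square}, $\p\in\bZ_P$. This completes the proof of Theorem~\ref{t:homology}, and with it that of Theorem~\ref{t:main}.

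\end{document}
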